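\documentclass[11pt]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\Gamma}
\newcommand{\AG}{A_\Gamma}
\newcommand{\OG}{\mathcal O_\Gamma}
\newcommand{\uE}{\underline{E}}
\newcommand{\inv}{^{-1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\FR}{\mathrm{FR}}
\newcommand{\cdq}{\operatorname{cd}_{\Q}}
\DeclareMathOperator{\vcd}{vcd}
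\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\title[Classifying spaces for automorphisms of RAAGs]{Cocompact classifying spaces of minimal dimension for automorphisms of RAAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bregman, Charney and Vogtmann proved that the outer automorphism group of a right-angled Artin group $\AG$ acts with finite stabilizers on a finite-dimensional contractible space. We show that $\Out(\AG)$ has such an action in which the quotient is compact, the dimension is exactly the virtual cohomological dimension, and every finite subgroup has contractible fixed set. The same is true of $\Aut(\AG)$, of the untwisted subgroup $U(\AG)$, and of every finite extension of $\AG$. In particular each of these groups has finitely many conjugacy classes of finite subgroups.
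\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The symmetric space of $\GL(n,\Z)$ and the Outer space of a free group $\F_n$ are both larger than group theory requires. Each retracts onto a complex with compact quotient whose dimension is the virtual cohomological dimension ($\vcd$) of the group acting \cite{Ash,CuVo}. These complexes also see all of the torsion, in the sense that every finite subgroup has a contractible, and in particular non-empty, fixed set. A $G$-CW complex with finite stabilizers and this last property is called a \emph{classifying space for proper actions}, or a model for $\uE G$. A contractible complex on which $G$ acts properly cannot have dimension less than $\vcd G$, so a cocompact model of that dimension is as good as one can ask for.

The groups $\GL(n,\Z)$ and $\Out(\F_n)$ are the two extreme cases of the outer automorphism group of a \emph{right-angled Artin group} (RAAG). The RAAG $\AG$ of a finite simplicial graph $\G$ is generated by the vertices of $\G$, subject to the relations that adjacent vertices commute. The main theorem of Bregman, Charney and Vogtmann \cite{BCV} gives a finite-dimensional contractible space $\OG$ on which $\Out(\AG)$ acts with finite stabilizers. That action is not cocompact, and the dimension of $\OG$ is in general well above the $\vcd$. They ask whether $\OG$ has a spine of dimension $\vcd$, and whether it is a classifying space for proper actions.

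Previous progress on these problems concerns subgroups of $\Out(\AG)$. Day and Wade \cite{DW} showed that a subgroup of finite index has a finite classifying space, and with Sale they gave an algorithm for the $\vcd$ \cite{DSW}. The untwisted subgroup $U(\AG)$ acts properly and cocompactly on the contractible complex $K_\G$ of Charney, Stambaugh and Vogtmann \cite{CSV}. The dimension of $K_\G$ can exceed $\vcd U(\AG)$ \cite{MV}, and Corrigan \cite{Cor} closed this gap under hypotheses on $\G$. Finite groups of untwisted outer automorphisms were realized on cube complexes by Hensel and Kielak \cite{HK2} and by Fioravanti \cite{Fio}. Bregman, Charney and Vogtmann \cite{BCV2} proved that every finite subgroup of a certain finite-index subgroup $U^0(\AG)\le U(\AG)$ fixes a point of $K_\G$, so that $U^0(\AG)$ has finitely many conjugacy classes of finite subgroups. They name graph automorphisms and finite subgroups of $\GL(n,\Z)$ as the obstacles to going further. Our main theorem applies to the whole group and to every graph.

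\begin{theorem}\label{thm:main}
Let $\G$ be a finite simplicial graph and let $G$ be $\Out(\AG)$, $\Aut(\AG)$ or $U(\AG)$. Then $G$ acts with finite stabilizers on a contractible simplicial complex $X$ such that
\begin{enumerate}
\item the quotient $X/G$ is compact,
\item $\dim X=\vcd G$, and
\item the fixed set of every finite subgroup of $G$ is contractible.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Each of these groups has finitely many conjugacy classes of finite subgroups. The normalizer and centralizer of every finite subgroup are of type VF, and so are finitely presented.
\end{corollary}

Statements of this kind do not follow formally from information about a subgroup of finite index. A group of type VF can have infinitely many conjugacy classes of finite subgroups \cite{LN}, and there are finite extensions of right-angled Coxeter groups with no model for $\uE$ of dimension $\vcd$ \cite{LP}. A main step in our proof is that finite extensions of RAAGs never behave in this way.

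\begin{theorem}\label{thm:ext}
If $E$ contains $\AG$ as a normal subgroup of finite index, then $E$ has a cocompact classifying space for proper actions whose dimension is the size of a largest clique of $\G$.
\end{theorem}

Here is a summary of the argument. Both theorems rest on the sets of vertices $S$ that separate $\G$ and lie in the link of some vertex. For Theorem~\ref{thm:ext} we associate to each minimal such $S$ a tree whose edge groups are the conjugates of $A_S$, in such a way that $E$ permutes the trees. A carefully chosen orbit in their product generates a cocompact CAT(0) cube complex. Two hyperplanes can cross only if their separating sets have adjacent links, and this bounds the dimension of each cube in terms of its stabilizer. The stabilizers are finite extensions of smaller RAAGs, so induction applies.

For Theorem~\ref{thm:main} we attach a set $S$ to each standard generator of $\Out(\AG)$ other than the graph automorphisms, namely the boundary of the piece of $\G$ on which it acts. Filtering by the size of $S$ gives a series of subgroups which are normal in all of $\Out(\AG)$. After refinement, each quotient is polycyclic, or a RAAG, or a product of automorphism groups of free products. We find optimal models for the relevant finite extensions of these quotients and then assemble them.

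The plan of breaking up $\Out(\AG)$ in this way goes back to Charney and Vogtmann \cite{ChVo} and Day and Wade \cite{DW}. The series in \cite{DW} is subnormal and depends on choices that graph automorphisms need not respect, which is why we construct a different one. The use of rational cohomological dimension, and the count in Section~\ref{sec:FR}, come from \cite{DSW}. The idea of realizing a finite group on a median subalgebra of a product is taken from \cite{Fio}.

We stress that $X$ is not constructed as a subspace of $\OG$. Theorem~\ref{thm:main} provides a complex with the properties asked for in \cite{BCV}, but it does not decide whether $\OG$ itself is a model for $\uE\Out(\AG)$ or retracts onto a spine.

Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:sep} deals with separating sets, and Theorem~\ref{thm:ext} is proved in Section~\ref{sec:ext}. Section~\ref{sec:FR} applies it to automorphisms of free products. The normal series is built in Section~\ref{sec:series}, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

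\section{Preliminaries}\label{sec:prelim}

Throughout, $\G$ is a finite simplicial graph with vertex set $V$, and $A=\AG$. Subsets of $V$ are identified with the full subgraphs they span.

\subsection{Graph terminology}\label{sec:graph}
The set of neighbors of $v\in V$ is $\lk(v)$, and $\st(v)=\lk(v)\cup\{v\}$. For $S\subseteq V$ put $\lk(S)=\bigcap_{s\in S}\lk(s)$, with $\lk(\emptyset)=V$. For $C\subseteq V$ let $\partial C$ be the set of vertices outside $C$ with a neighbor in $C$.

An \emph{$S$-component} is a connected component $C$ of $\G\setminus S$. Then $\st(v)\subseteq S\cup C$ for all $v\in C$. We call $C$ \emph{full} if $\partial C=S$. Every $S$-component that meets $\lk(S)$ is full.

Write $u\le v$ if $\lk(u)\subseteq\st(v)$. This is a preorder, and $u,v$ are \emph{equivalent} if $u\le v\le u$. Equivalent vertices have the same star or the same link. The \emph{twist class} $W_u$ is the clique of all vertices with the same star as $u$. If $|W_u|\ge2$ then $W_u$ is an entire equivalence class. Indeed, if $u\le v$ and $u'\in W_u\setminus\{u\}$, then $v\in\st(u')=\st(u)$.

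\subsection{Special subgroups}
For $S\subseteq V$ let $A_S$ be the subgroup generated by $S$. It is the RAAG of the subgraph $S$, and killing the other generators retracts $A$ onto it. Conjugates of these subgroups are called \emph{parabolic}. We use the following standard facts (see \cite{Ser,AM}).
\begin{itemize}
\item The normalizer of $A_S$ is $A_S\times A_{\lk(S)}$, and its centralizer is $Z(A_S)\times A_{\lk(S)}$. The center $Z(A_S)$ is the direct factor of $A_S$ generated by the $s\in S$ with $S\subseteq\st(s)$.
\item $A_S$ is conjugate into $A_{S'}$ only if $S\subseteq S'$.
\item An intersection of finitely many parabolic subgroups is parabolic.
\item The cohomological dimension of $A$, over $\Z$ or $\Q$, is the size of a largest clique.
\end{itemize}
Note that $\Inn(A)=A/Z(A)$ is a RAAG, as is any finite direct product of RAAGs.

\subsection{Automorphisms}\label{sec:aut}
By Laurence and Servatius \cite{Lau,Ser}, $\Aut(A)$ is generated by graph automorphisms together with
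\begin{itemize}
\item \emph{inversions} $u\mapsto u\inv$,
\item \emph{transvections} $u\mapsto uv$, where $u\le v$ and $u\neq v$, and
\item \emph{partial conjugations} $\chi_{x,D}$, which conjugate a component $D$ of $\G\setminus\st(x)$ by $x$.
\end{itemize}
In each case all other generators are fixed. These three families generate a subgroup $\Out^0(A)\le\Out(A)$. Omitting the transvections with $u$ adjacent to $v$ gives the subgroup $U^0(A)$. Both are normalized by graph automorphisms, and $U(A)=U^0(A)\cdot\Aut(\G)$. The group $\Out(A)$ is virtually torsion-free \cite{ChVo}, and hence so are $U(A)$ and $\Aut(A)$.

The action of $\Out^0(A)$ on $H_1(A)=\Z^V$ is block triangular with respect to $\le$. So for each equivalence class $W$, taking the $W\times W$ block is a homomorphism. This remains true after adjoining the graph automorphisms that preserve $W$.

An outer automorphism is \emph{inner on} a subgroup $H$ if some representative restricts to the identity on $H$.

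\subsection{Tight groups}
Write $\cdq$ for cohomological dimension over $\Q$. It does not increase on passing to subgroups, and it is unchanged on passing to a subgroup of finite index or a quotient by a finite normal subgroup. The rational chain complex of a model for $\uE G$ is a projective resolution. Thus every model has dimension at least $\cdq G$, and $G$ is of type FP over $\Q$ if there is a cocompact model. By equivariant simplicial approximation, a cocompact model may be taken to be simplicial without increasing its dimension.

\begin{definition}
A group $G$ is \emph{tight} if there is a cocompact model for $\uE G$ of dimension $\cdq G$.
\end{definition}

If $G$ is tight and virtually torsion-free then this dimension is $\vcd G$, since $\vcd G$ lies between $\cdq G$ and the dimension of any model. If $G/F$ is tight with $F$ finite, then $G$ is tight. The group $\GL(n,\Z)$ is tight, because the well-rounded retract \cite{Ash} is a cocompact equivariant deformation retract of the symmetric space, and its dimension $\binom n2$ is the Hirsch length of the unitriangular subgroup.

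We will use Fel'dman's theorem \cite[Theorem 5.5]{Bieri}: if $N$ and $G/N$ are of type FP over $\Q$, then
\begin{equation}\label{eq:add}
\cdq G=\cdq N+\cdq G/N .
\end{equation}
The next lemma is due to L\"uck; see \cite{Luck,LW}.

\begin{lemma}\label{lem:cells}
Let $Y$ be a cocompact $G$-CW complex with $Y^F$ contractible for every finite $F\le G$. Suppose that for each cell $\sigma$ there is a cocompact model for $\uE G_\sigma$ of dimension at most $d-\dim\sigma$. Then there is a cocompact model for $\uE G$ of dimension at most $d$.
\end{lemma}

\begin{proof}
The product $Y\times\uE G$ is a model for $\uE G$. It is built by attaching one piece $G\times_{G_\sigma}(D^{\dim\sigma}\times\uE G)$ for each orbit of cells $\sigma$. As a $G_\sigma$-space, $\uE G$ is homotopy equivalent to the given model for $\uE G_\sigma$. Working up the skeleta of $Y$, substitute that model in each piece and make the attaching map cellular. This does not change the $G$-homotopy type.
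\end{proof}

\begin{lemma}\label{lem:extension}
Let $N$ be normal in $G$. If $G/N$ is tight and the preimage in $G$ of every finite subgroup of $G/N$ is tight, then $G$ is tight. In particular virtually polycyclic groups are tight.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cells} to a cocompact model for $\uE(G/N)$ of dimension $\cdq G/N$, and use \eqref{eq:add}. A finite extension of $\Z^n$ acts properly and cocompactly by isometries on $\R^n$, so it is tight. An infinite virtually polycyclic group has a normal subgroup $\Z^n$ with $n\ge1$, so the last statement follows by induction on Hirsch length.
\end{proof}

\begin{lemma}\label{lem:product}
Let $E$ act on a finite set $I$, with stabilizers $E_i$. Suppose that $E$ contains a direct product $\prod_{i\in I}N_i$ with finite index, and that $gN_ig\inv=N_{gi}$ for all $g\in E$. If $E_i/\prod_{j\ne i}N_j$ is tight for each $i$, then $E$ is tight.
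\end{lemma}

\begin{proof}
For one $i$ in each orbit choose a cocompact simplicial model $X_i$ of dimension $\cdq N_i$ for $E_i/\prod_{j\neq i}N_j$. The union of the spaces $E\times_{E_i}X_i$ has one component $X_j$ for each $j\in I$, so $E$ acts on $\prod_{j\in I}X_j$. This action is proper and cocompact, and becomes simplicial after barycentric subdivision. The fixed set of a finite subgroup $F$ is the product of the contractible spaces $X_j^{F\cap E_j}$, one for each $F$-orbit in $I$. The dimension is $\cdq E$ by \eqref{eq:add}.
\end{proof}

\subsection{Free products}\label{sec:free}
Let $B=B_1*\dots*B_p*\F_m$, where the $B_i$ are non-trivial RAAGs, which we call the \emph{factors}. They need not be freely indecomposable. A \emph{Grushko tree} is a cocompact $B$-tree with trivial edge stabilizers whose non-trivial vertex stabilizers are exactly the conjugates of the factors.

\begin{theorem}[Hensel--Kielak \cite{HK1}]\label{thm:HK}
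Suppose $\widehat B$ contains $B$ as a normal subgroup of finite index and permutes the conjugacy classes of the factors. Then $\widehat B$ acts on a tree which is a Grushko tree for $B$.
\end{theorem}

For $p+m\ge2$ this is their relative Karrass--Pietrowski--Solitar theorem, applied to the image of $\widehat B$ in $\Aut(B)$. For $p+m\le 1$ the tree is a point or a line.

The \emph{Fouxe-Rabinovitch group} $\FR\le\Out(B)$ consists of the outer automorphisms that are inner on every factor. It is generated by conjugations of a single factor by a standard generator outside it, together with the maps $u\mapsto u\inv$ and $u\mapsto ux$, where $u$ is a basis element of $\F_m$ and $x\ne u$ is a standard generator of $B$ (\cite{FR}; see also \cite{DW}).

For $p+m\geq 2$ let $K$ be the spine of the Guirardel--Levitt outer space. This is the geometric realization of the set of minimal Grushko trees with no vertices of valence two, ordered by collapse.

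\begin{theorem}\label{thm:GL}
The subgroup of $\Out(B)$ that permutes the conjugacy classes of the factors acts on $K$, and the following hold.
\begin{enumerate}
\item Each of its finite subgroups has contractible fixed set.
\item $\FR$ acts cocompactly.
\item Let $T$ be a vertex of $K$ and let $n_i$ be the valence of the vertex of $T/B$ with group $B_i$. The elements of $\FR$ that fix $T$ and act trivially on $T/B$ form a group isomorphic to $\prod_i B_i^{n_i}/Z(B_i)$, where each center is embedded diagonally.
\end{enumerate}
\end{theorem}

In (1) the fixed set is non-empty by Theorem~\ref{thm:HK}, and it is then contractible by \cite[Section 8]{GL2}, since outer space retracts equivariantly to $K$. For (2) and (3) see \cite{GL1} and \cite{DW,DSW}.

\section{Separating sets}\label{sec:sep}

In this section we collect the properties of separating sets that are used in both halves of the proof. For $S\subseteq V$ and an $S$-component $C$ write
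\[
B_S=A_{\lk(S)},\qquad B_{S,C}=A_{\lk(S)\cap C}.
\]
We identify $B_S$ with the quotient of the normalizer of $A_S$ by $A_S$. There are no edges between different $S$-components, so
\begin{equation}\label{eq:BS}
B_S=B_{S,C_1}*\dots*B_{S,C_p}*\F_m ,
\end{equation}
where the $C_i$ are the $S$-components that meet $\lk(S)$ and have at least two vertices, and $\F_m$ is free on the vertices $u$ with $\lk(u)=S$. We always give $B_S$ this decomposition. Note also that $\lk(S\cup C)=\emptyset$, so $A_{S\cup C}$ is its own normalizer.

\subsection{Invariant subgroups}

\begin{lemma}\label{lem:invariant}
Suppose there are at least two full $S$-components. Then $\Out^0(A)$ preserves the conjugacy class of $A_S$, and that of $A_{S\cup C}$ for each full $S$-component $C$ with $|C|\ge2$.
\end{lemma}

\begin{proof}
Let $\Delta$ be $S$ or $S\cup C$. Looking at the generators, it is enough to check that
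\begin{itemize}
\item[(i)] if $u\in\Delta$ and $u\le v$ then $v\in\Delta$, and
\item[(ii)] if $x\notin\Delta$ then $\Delta$ meets at most one component of $\G\setminus\st(x)$.
\end{itemize}
If $u\in S$ then $\lk(u)$ meets two $S$-components. So does $\st(v)$, and therefore $v\in S$. If $u\in C$ then $u$ has a neighbor $u'\in C$, and $v\in\st(u')\subseteq S\cup C$. This proves (i). For (ii), choose a full component $C'$ not containing $x$, taking $C'=C$ if $\Delta=S\cup C$. Then $C'$ is connected, misses $\st(x)$ and contains a neighbor of each vertex of $S$. Hence $(S\cup C')\setminus\st(x)$ is connected.
\end{proof}

\begin{lemma}\label{lem:containing}
Let $C$ be an $S$-component. The conjugates of $A_{S\cup C}$ that contain $A_S$ are the groups $bA_{S\cup C}b\inv$ with $b\in B_S$. If an automorphism preserves $A_S$ and sends $A_{S\cup C}$ to $bA_{S\cup C}b\inv$, then the induced automorphism of $B_S$ sends $B_{S,C}$ to $bB_{S,C}b\inv$.
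\end{lemma}

\begin{proof}
Suppose $g\inv A_Sg\le A_{S\cup C}$ and let $q$ be the retraction onto $A_{S\cup C}$. Then $g\inv A_Sg=q(g)\inv A_Sq(g)$. So $gq(g)\inv$ normalizes $A_S$, and $g\in B_SA_{S\cup C}$. For the second statement, intersect with the normalizer of $A_S$.
\end{proof}

\subsection{Crossing and parallel sets}
Let $\cS$ be the collection of sets $S\subseteq V$ such that $\lk(S)\ne\emptyset$, there are at least two $S$-components, and no proper subset of $S$ disconnects $\G$. For $S\in\cS$ every $S$-component $C$ is full, since $\partial C$ disconnects $\G$. If $\G$ is not complete then some $\lk(v)$ disconnects it, and a minimal disconnecting subset of $\lk(v)$ lies in $\cS$. So $\cS\neq\emptyset$ in that case.

For distinct $S,S'\in\cS$, say that $S'$ \emph{crosses} $S$ if it meets two $S$-components, and is \emph{parallel} to $S$ otherwise. These notions are standard in graph theory \cite{PS}.

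\begin{lemma}\label{lem:cross}
Crossing is symmetric. Moreover:
\begin{enumerate}
\item If $S$ and $S'$ cross then $\lk(S)\subseteq S'$.
\item If $S$ and $S'$ are parallel, there are an $S$-component $C$ and an $S'$-component $C'$, each with at least two vertices, such that
\[
S'\subseteq S\cup C,\qquad S\subseteq S'\cup C',\qquad C\cup C'=V\setminus(S\cap S').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By minimality neither set contains the other. Suppose $S'$ is parallel to $S$, so that $S'\setminus S$ lies in one $S$-component $C$. Every other $S$-component misses $S'$ and contains a neighbor of each vertex of $S\setminus S'$. So these components and $S\setminus S'$ all lie in one $S'$-component $C'$. Thus $S$ is parallel to $S'$, we have $|C'|\ge2$, and $C\cup C'=V\setminus(S\cap S')$. By symmetry $|C|\ge2$.

If $S$ and $S'$ cross, then a vertex of $\lk(S)$ has neighbors in two $S'$-components, so it lies in $S'$.
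\end{proof}

\section{Finite extensions of RAAGs}\label{sec:ext}

In this section we prove Theorem~\ref{thm:ext}. Fix a group $E$ containing $A$ as a normal subgroup of finite index, and assume that $\G$ is not complete.

\subsection{A tree for each separating set}
For $S\in\cS$ let $\cC_S$ be the set of conjugates of $A_S$ in $A$. Let $\cV_S$ be the set of conjugates of the groups $A_{S\cup C}$, where $C$ is an $S$-component with $|C|\ge2$. Let $I_S$ be the bipartite graph on $\cC_S\sqcup\cV_S$ whose edges are given by inclusion. By Lemma~\ref{lem:containing}, the set $\Omega_S$ of neighbors of the vertex $A_S$ is the $B_S$-set $\bigsqcup_{|C|\ge2}B_S/B_{S,C}$.

The one-vertex $S$-components lie in $\lk(S)$. So $A$ is the fundamental group of a star-shaped graph of groups with central group $A_S\times B_S$, leaf groups $A_{S\cup C}$ for $|C|\ge2$, and edge groups $A_S\times B_{S,C}$. Comparing stabilizers shows that $I_S$ is its Bass--Serre tree. (Compare the trees of cylinders of \cite{GL3}.)

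Every outer automorphism is the product of a graph automorphism and an element of $\Out^0(A)$. By Lemma~\ref{lem:invariant}, conjugation therefore defines actions of $E$ on $\cS$ and on $\bigsqcup_S I_S$, with $gI_S=I_{gS}$. The edge groups of $I_S$ are too large for our dimension count, so we modify it. The group $\widehat B_S=N_E(A_S)/A_S$ contains $B_S$ as a normal subgroup of finite index and acts on $\Omega_S$.

\begin{lemma}\label{lem:Lambda}
There is a cocompact $\widehat B_S$-tree $\Lambda_S$, with at least one edge, whose vertex set contains $\Omega_S$ equivariantly, and such that $B_S$ acts freely on the edges and on the vertices outside $\Omega_S$.
\end{lemma}

\begin{proof}
Taking stabilizers in $B_S$ gives a bijection from the points of $\Omega_S$ with non-trivial stabilizer to the conjugates of the factors in \eqref{eq:BS}. So $\widehat B_S$ permutes these conjugates. Theorem~\ref{thm:HK} gives a $\widehat B_S$-tree in which we may identify those points of $\Omega_S$ with the vertices having non-trivial $B_S$-stabilizer. Any other $\omega\in\Omega_S$ has finite stabilizer in $\widehat B_S$, and after subdividing, this stabilizer fixes a vertex. For one $\omega$ in each orbit join $\omega$ to such a vertex by a new edge, and extend equivariantly. If the result were a point then there would be only one $S$-component.
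\end{proof}

Choose $\Lambda_S$ for one $S$ in each $E$-orbit. In $I_S$, remove the vertex $A_S$ and its open edges, and glue in $\Lambda_S$ along $\Omega_S$. Do this $E$-equivariantly at every vertex of $\bigsqcup_S\cC_S$. We obtain trees $T_S$, for $S\in\cS$, and an action of $E$ on their disjoint union. For every $S$ we write $\Lambda_S\subseteq T_S$ for the subtree that has replaced the vertex $A_S$. By construction:
\begin{itemize}
\item $T_S=A\cdot\Lambda_S$, and $A$ acts cocompactly on $T_S$.
\item If $a\in A$, the stabilizer $P_e\le A$ of an edge $e$ of $a\Lambda_S$ is $aA_Sa\inv$.
\item The stabilizer in $A$ of a vertex of $T_S$ belongs to $\cC_S\cup\cV_S$, so it is a proper parabolic subgroup.
\end{itemize}

\subsection{Choosing an orbit}
The group $E$ acts on the set $\Pi=\prod_{S\in\cS}T_S^{(0)}$ by $(gx)_{gS}=g(x_S)$. An edge $e$ of some $T_S$ divides $\Pi$ into two \emph{halfspaces}, and two edges divide it into four \emph{quadrants}. We say that two edges \emph{cross on} a subset of $\Pi$ if that subset meets all four quadrants. Two edges of the same tree never cross.

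\begin{proposition}\label{prop:point}
There is a point $p\in\Pi$ with the following property. If edges $e\subseteq T_S$ and $f\subseteq T_{S'}$ cross on the orbit $Ep$, then $S$ and $S'$ cross.
\end{proposition}

\begin{proof}
Let $S$ and $S'$ be parallel, with $C$ and $C'$ as in Lemma~\ref{lem:cross}. We first construct a subgraph of $T_S\times T_{S'}$ which plays the part of Guirardel's core \cite{Gui}. Consider the vertices $\omega=A_{S\cup C}$ of $\Lambda_S$ and $\omega'=A_{S'\cup C'}$ of $\Lambda_{S'}$, and put
\[
R_0=(\Lambda_S\times\{\omega'\})\cup(\{\omega\}\times\Lambda_{S'}),\qquad R_{S,S'}=A\cdot R_0 .
\]
The group $A_S$ fixes $\omega'$. It fixes no edge of $T_{S'}$, since $S\not\subseteq S'$. So over each edge $e$ of $T_S$ there is exactly one edge of $R_{S,S'}$, namely $e\times\{y\}$, where $y$ is the unique fixed point of $P_e$ in $T_{S'}$. The same holds with the two trees exchanged. Since $R_{S,S'}$ is the union of its edges, this description shows that $gR_{S,S'}=R_{gS,gS'}$ for all $g\in E$.

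We claim that $R_{S,S'}$ is connected. As $R_0$ is connected, it suffices to show that $vR_0$ meets $R_0$ for each $v\in V$. By Lemma~\ref{lem:cross} and symmetry we may assume $v\in S'\cup C'$, so that $v$ fixes $\omega'$. If $v\in S\cup\lk(S)$ then $v$ preserves $\Lambda_S$. Otherwise $v$ lies in an $S$-component $D$ with $|D|\ge2$, and it fixes the vertex $A_{S\cup D}$ of $\Lambda_S$. In both cases $vR_0$ meets $R_0$.

Now let $e\subseteq T_S$ and $f\subseteq T_{S'}$ be edges. Deleting the open edge over $e$ cuts $R_{S,S'}$ into exactly two components, one over each side of $e$. One of them does not contain the edge over $f$, so it lies over a single side of $f$. Thus the vertices of $R_{S,S'}$ miss one of the four quadrants.

It remains to find $p$ with $(p_S,p_{S'})\in R_{S,S'}$ for all parallel pairs, since the same is then true of every point of $Ep$. Order $V$ totally. Let $D_S$ be the $S$-component containing the first vertex outside $S$. Let $p_S$ be the vertex $A_{S\cup D_S}$ if $|D_S|\ge2$, and any vertex of $\Lambda_S$ otherwise. For a parallel pair as above, the first vertex outside $S\cap S'$ lies in $C\cup C'$, say in $C$. It is then also the first vertex outside $S$. So $D_S=C$, and $(p_S,p_{S'})\in\{\omega\}\times\Lambda_{S'}\subseteq R_{S,S'}$.
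\end{proof}

\subsection{The cube complex}
Fix such a point $p$. The set $\Pi$ is a median algebra under the coordinatewise median. The subalgebra generated by $Ep$ has finite intervals, so it is the vertex set of a CAT(0) cube complex $Y$, whose hyperplanes correspond to the partitions of $Y^{(0)}$ into two non-empty convex sets \cite{Che,Rol}. The group $E$ acts on $Y$.

Every hyperplane of $Y$ is induced by an edge of some $T_S$. Indeed, the endpoints of a dual edge are separated by some tree edge $e$. The halfspaces of $e$ partition $Y^{(0)}$ into convex sets, and only one hyperplane separates two adjacent vertices.

If two hyperplanes cross, then edges inducing them cross on $Y^{(0)}$. They also cross on $Ep$, because the complement of a quadrant is a subalgebra: if the median of three points lies in two halfspaces, then each halfspace contains two of the points, so some point lies in both. By Proposition~\ref{prop:point}, the hyperplanes through a $k$-cube are therefore induced by edges of trees $T_{S_1},\dots,T_{S_k}$ where the $S_i$ are distinct and pairwise crossing. In particular $Y$ is finite-dimensional.

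\begin{lemma}\label{lem:stab}
The pointwise stabilizer in $A$ of a $k$-cube of $Y$ is conjugate to $A_Q$ for some $Q\subsetneq V$ with $k+\cdq A_Q\le\cdq A$.
\end{lemma}

\begin{proof}
The stabilizer is an intersection of finitely many vertex stabilizers of the trees. So it is conjugate to some $A_Q$ with $Q\ne V$. Let $e_i\subseteq T_{S_i}$ induce the hyperplanes of the cube. The stabilizer fixes vertices on both sides of $e_i$, so it fixes $e_i$, and hence $Q\subseteq S_i$. Choose $x_i\in\lk(S_i)$. By Lemma~\ref{lem:cross}, $x_i\in S_j$ for $j\ne i$. So $x_1,\dots,x_k$ are pairwise adjacent, and each is adjacent to all of $Q$. Every clique of $Q$ thus extends to a clique of $\G$ with $k$ more vertices.
\end{proof}

The proof of the next lemma follows Sageev's cocompactness argument \cite{Sag}.

\begin{lemma}\label{lem:cocompact}
$A$ acts cocompactly on $Y$.
\end{lemma}

\begin{proof}
Every cube lies in a maximal cube, and a maximal cube is determined by its hyperplanes. So it suffices to show that there are finitely many $A$-orbits of sets of edges that pairwise cross on $Ep$.

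Write $Ep=A\Pi_0$ with $\Pi_0$ finite. For each $S$ choose a finite subtree $K_S\subseteq T_S$ which contains the $S$-coordinates of $\Pi_0$, meets $vK_S$ for each $v\in V$, and satisfies $AK_S=T_S$. We work in the Cayley graph of $(A,V)$. This is the $1$-skeleton of a finite-dimensional CAT(0) cube complex, the universal cover of the Salvetti complex. For an edge $e\subseteq T_S$ let $X_e\subseteq A$ be the combinatorial convex hull of the non-empty set $\{a\in A: e\subseteq aK_S\}$. Note that $X_{ae}=aX_e$.

The set just described is a finite union of $P_e$-orbits. If $P_e=gA_Sg\inv$, it therefore lies in a bounded neighborhood of the convex set $gA_S$. By finite-dimensionality so does its hull, and so $X_e$ is also a finite union of $P_e$-orbits. Since there are finitely many $A$-orbits of edges, it follows that only finitely many edges $e$ have $1\in X_e$.

Suppose $e\subseteq T_S$ and $f\subseteq T_{S'}$ have $X_e\cap X_f=\emptyset$. For $a\notin X_e$ the tree $aK_S$ lies on one side of $e$. Because $aK_S$ meets $avK_S$, this side does not change along a path avoiding $X_e$. Let $h$ be the side obtained for $a\in X_f$. Similarly let $h'$ be the side of $f$ containing $aK_{S'}$ for $a\in X_e$. Given any $a\in A$, take a shortest path from $a$ to $X_e\cup X_f$. If it ends in $X_f$ then it avoids $X_e$, so $aK_S\subseteq h$. If it ends in $X_e$ then $aK_{S'}\subseteq h'$. Hence $Ep$ misses the quadrant opposite to $(h,h')$.

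So for a set of pairwise crossing edges, the convex sets $X_e$ meet pairwise. By the Helly property they have a common point, which we may translate to $1$. This leaves finitely many possibilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
We must show that $E$ is tight, and we induct on $|V|$. If $\G$ is complete, use Lemma~\ref{lem:extension}. Otherwise let $E$ act on the barycentric subdivision of $Y$. The action is cocompact by Lemma~\ref{lem:cocompact}. Finite subgroups have non-empty convex fixed sets, since $Y$ is a complete CAT(0) space. Let $\sigma$ be a simplex whose interior lies in the interior of a $k$-cube, so that $\dim\sigma\le k$. The group in Lemma~\ref{lem:stab} is normal and of finite index in $E_\sigma$. By induction $E_\sigma$ is tight, and $\cdq E_\sigma\le\cdq A-\dim\sigma$. Now apply Lemma~\ref{lem:cells}.
\end{proof}

\section{Automorphisms of free products}\label{sec:FR}

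In this section $B=B_1*\dots*B_p*\F_m$ is as in Section~\ref{sec:free}. Let $J\subseteq\{1,\dots,p\}$ be a set of indices for which $B_j$ is free abelian. Let $\FR_J\le\Out(B)$ be the group of elements that preserve the conjugacy class of every factor and are inner on $B_i$ for $i\notin J$. Thus $\FR_\emptyset=\FR$ and $\FR_J/\FR=\prod_{j\in J}\GL(B_j)$.

\begin{proposition}\label{prop:FR}
Suppose $G\le\Out(B)$ permutes the conjugacy classes of the factors, preserves $J$, and contains $\FR_J$ with finite index. Then $G$ is tight.
\end{proposition}

\begin{proof}
In $G/\FR$, the stabilizer of $j\in J$ modulo the other linear factors maps onto $\GL(B_j)$ with finite kernel. So $G/\FR$ is tight by Lemma~\ref{lem:product}. By Lemma~\ref{lem:extension} we may therefore assume $J=\emptyset$.

If $p+m\le1$ then $G$ is finite. If $p=0$ and $m\ge2$ then $G=\Out(\F_m)$ acts properly on $K$, which has dimension $2m-3$, and $G$ contains $\Z^{2m-3}$ \cite{CuVo}. So $G$ is tight by Theorem~\ref{thm:GL}.

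Now let $p\ge1$ and $p+m\ge2$. Put $d_i=\cdq B_i$ and let $z_i$ be the rank of $Z(B_i)$. Number the factors so that $d_1$ is largest, and set
\[
d=(p+2m-2)d_1+\sum_i(d_i-z_i).
\]
Let $\sigma$ be a simplex of $K$, given by a tree $T$ and a chain of its collapses. The group in Theorem~\ref{thm:GL}(3) is normal and of finite index in $G_\sigma$. It is isomorphic to the RAAG $\prod_i\big(\Inn(B_i)^{n_i}\times Z(B_i)^{n_i-1}\big)$. By Theorem~\ref{thm:ext}, $G_\sigma$ is tight, with $\cdq G_\sigma=\sum_i(n_id_i-z_i)$.

Let $t$ be the number of vertices of $T/B$ with trivial group. Each collapse lowers this number, so $\dim\sigma\le t$. The graph $T/B$ has $p+t+m-1$ edges and these $t$ vertices have valence at least three. Hence $t+\sum_i(n_i-1)\le p+2m-2$, and
\[
\dim\sigma+\cdq G_\sigma\le t+\sum_i(n_i-1)d_i+\sum_i(d_i-z_i)\le d .
\]
By Theorem~\ref{thm:GL} and Lemma~\ref{lem:cells} there is a cocompact model for $\uE G$ of dimension at most $d$. Finally, there is a tree with $t=0$, $n_1=p+2m-1$ and all other $n_i=1$. Its stabilizer has rational cohomological dimension $d$, so $\cdq G\ge d$.
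\end{proof}

\section{A normal series}\label{sec:series}

In this section $O$ is either $\Out^0(A)$ or $U^0(A)$, and $G=O\cdot\Aut(\G)$ is accordingly $\Out(A)$ or $U(A)$. We construct a series of normal subgroups of $G$ and identify its quotients.

\subsection{Seams}
Call $S\subseteq V$ \emph{saturated} if it is a union of twist classes, and let $\|S\|$ be the number of these classes. Stars are saturated. If $S$ is saturated, then so are each $S$-component $C$ and its boundary $\partial C$. An $S$-component is \emph{flat} if it is full and consists of a single twist class. Flat components are contained in $\lk(S)$.

\begin{definition}
A \emph{seam} is a saturated set $S$ with $\lk(S)\ne\emptyset$ such that either
\begin{itemize}
\item[(I)] there are at least two full $S$-components, or
\item[(II)] there is exactly one full $S$-component $W$, and it is flat.
\end{itemize}
Let $\cB$ be the set of seams and $\cB_k$ the set of those with $\|S\|=k$.
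\end{definition}

In type II we have $W=\lk(S)$. Moreover $W$ is then an equivalence class, since a vertex with the same link as a vertex of $W$ lies in $\lk(S)$.

For a seam $S$ let $\cF_S$ consist of $A_S$ and the groups $A_{S\cup C}$, where $C$ runs over the $S$-components that are not flat. Define
\begin{align*}
O(S)&=\{\phi\in O:\phi\text{ preserves the conjugacy class of each member of }\cF_S\},\\
H_S&=\{\phi\in O:\phi\text{ is inner on each member of }\cF_S\},\\
N_k&=\langle H_S: S\in\cB,\ \|S\|\le k\rangle,\qquad N_{-1}=1.
\end{align*}
Note that $H_S$ is normal in $O(S)$.

\begin{lemma}\label{lem:generators}
\leavevmode
\begin{enumerate}
\item For $u\in V$ the set $\partial W_u$ is a seam. The group $H_{\partial W_u}$ contains the inversion of $u$ and every transvection $u\mapsto uv$ in $O$.
\item If $D$ is a component of $\G\setminus\st(x)$, then $\partial D$ is a seam and $\chi_{x,D}\in H_{\partial D}$.
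\end{enumerate}
In particular $N_k=O$ for $k\ge|V|$.
\end{lemma}

\begin{proof}
In (1), $W_u$ is a flat $\partial W_u$-component and the automorphism fixes every vertex outside it. In (2), $x\in\lk(\partial D)$, so $D$ and the $\partial D$-component of $x$ are distinct full components. The automorphism is conjugation by $x$ on $A_{\partial D\cup D}$ and fixes every vertex outside $D$.
\end{proof}

\subsection{Normality}

\begin{lemma}\label{lem:stabilizer}
If $S\in\cB_k$, then $O$ is generated by $O(S)$ and $N_{k-1}$.
\end{lemma}

\begin{proof}
Inversions lie in $O(S)$. A transvection $u\mapsto uv$ in $O$ lies in $O(S)$ except possibly in the following two cases. In each we show that $\|\partial W_u\|<k$, so that it lies in $N_{k-1}$ by Lemma~\ref{lem:generators}.

Suppose first that $u\in S$ and $v\notin S$. Then $\lk(u)\subseteq\st(v)$ meets at most one $S$-component. So $S$ has type II and $v$ lies in its full component. Hence $S=\partial W_v$ and $\st(u)\subsetneq\st(v)$, which gives $\|\partial W_u\|<k$. Suppose next that $u$ lies in a component $C$ which is not flat, and $v\notin S\cup C$. Then $\st(v)$ misses $C$, so $\lk(u)\subseteq S$ and $C=\{u\}=W_u$. Since $C$ is not flat, $\partial W_u\subsetneq S$.

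Now consider a partial conjugation $\chi_{x,D}$. If $x\in S$ it preserves every member of $\cF_S$, so assume that $x$ lies in an $S$-component $C_0$. If $D\subseteq C_0$ it again preserves every member of $\cF_S$. If $D$ misses $S\cup C_0$, then $D$ is an $S$-component, because the $S$-components other than $C_0$ miss $\st(x)$. In that case $\partial D\subseteq S$, and Lemma~\ref{lem:generators} puts $\chi_{x,D}$ in $H_S$ or in $N_{k-1}$.

The remaining possibility is that $D$ meets $S$. Then $x\notin\lk(S)$, so for either type of seam there is a full component $C_1\ne C_0$. The set $(S\cup C_1)\setminus\st(x)$ is connected, so $D$ is the only component of $\G\setminus\st(x)$ that meets $S$. The product of all the partial conjugations by $x$ is inner. Hence the class of $\chi_{x,D}$ lies in the group generated by those already considered.
\end{proof}

\begin{proposition}\label{prop:normal}
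Each $N_k$ is normal in $G$, and for $S\in\cB_k$ the group $H_SN_{k-1}$ is normal in $O$.
\end{proposition}

\begin{proof}
Assume by induction that $N_{k-1}$ is normal in $G$. Then $H_SN_{k-1}$ is normalized by $O(S)$ and by $N_{k-1}$, so it is normal in $O$ by Lemma~\ref{lem:stabilizer}. Thus $N_k$ is normal in $O$. A graph automorphism $\gamma$ conjugates $H_S$ to $H_{\gamma S}$, so it also normalizes $N_k$.
\end{proof}

\subsection{Homomorphisms attached to a seam}
Let $S$ be a seam and $r\colon A\to B_S$ the retraction. Put $G_S=O\cdot\{\gamma\in\Aut(\G):\gamma S=S\}$. We claim that the formula
\[
\rho_S([\phi])=[\,r\circ\phi|_{B_S}]
\]
defines a homomorphism $\rho_S\colon G_S\to\Out(B_S)$. Changing the representative $\phi$ changes $r\circ\phi|_{B_S}$ by an inner automorphism of $B_S$. In type I, Lemma~\ref{lem:invariant} lets us choose $\phi$ preserving $A_S$, and then $r\circ\phi|_{B_S}$ is the induced automorphism of the normalizer of $A_S$ modulo $A_S$. In type II it is the block of the action on $H_1(A)$ belonging to the equivalence class $\lk(S)$. This proves the claim.

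A graph automorphism whose class lies in $O$ preserves every seam. In type I this follows from Lemma~\ref{lem:invariant}, and in type II from the invertibility of the block just mentioned. So the action of $\Aut(\G)$ on $\cB$ induces an action of $G$ in which $O$ acts trivially, and $G_S$ is the stabilizer of $S$. By Lemmas~\ref{lem:invariant} and~\ref{lem:containing}, $\rho_S(O)$ preserves the conjugacy class of each factor in \eqref{eq:BS}; in type II there is nothing to check. Hence $\rho_S(G_S)$ permutes these classes, and it preserves the set $J$ of those that come from flat components.

Call an $S$-component $C$ \emph{remote} if it is full and misses $\lk(S)$. Then $|C|\ge2$ and $S$ has type I. Define
\[
\mu_{S,C}\colon O\to\Aut(B_S),\qquad \mu_{S,C}([\phi])=r\circ\phi|_{B_S},
\]
where $\phi$ is a representative preserving $A_{S\cup C}$. Such a representative exists by Lemma~\ref{lem:invariant}. The choice does not matter, since $A_{S\cup C}$ is self-normalizing and is killed by $r$. By Lemma~\ref{lem:containing} we may choose $\phi$ to preserve $A_S$ as well. So $\mu_{S,C}$ is a homomorphism, and it lifts $\rho_S|_O$.

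\begin{lemma}\label{lem:vanish}
If $S,S'$ are seams with $S\not\subseteq S'$, then $\rho_S$ and all the $\mu_{S,C}$ are trivial on $H_{S'}$.
\end{lemma}

\begin{proof}
We claim that $B_S$ lies in a member of $\cF_{S'}$, and that for each remote $C$ so does $\langle B_S,c\rangle$ for some $c\in C$.

Suppose $\lk(S)\not\subseteq S'$. Then $(S\cup\lk(S))\setminus S'$ is a join of two non-empty sets, so it lies in one $S'$-component $C'$. This contains a vertex $s\in S$ and a vertex outside the saturated set $S$, so it is not flat. Any neighbor $c\in C$ of $s$ lies in $S'\cup C'$, so $A_{S'\cup C'}$ is as claimed. Suppose instead that $\lk(S)\subseteq S'$. A vertex $c\in C$ is adjacent to no vertex of the non-empty set $\lk(S)$, so it does not lie in a flat $S'$-component. The claim follows in this case too.

Thus $\rho_S$ is trivial on $H_{S'}$. Given $C$, represent an element of $H_{S'}$ by an automorphism $\phi$ that fixes $\langle B_S,c\rangle=B_S*\langle c\rangle$ pointwise. Write $\phi(A_{S\cup C})=gA_{S\cup C}g\inv$, so that $g\inv cg\in A_{S\cup C}$. Applying the retraction $q$ onto $B_S*\langle c\rangle$ gives $q(g)\inv c\,q(g)\in\langle c\rangle$. Free factors are malnormal, so $q(g)\in\langle c\rangle$ and $r(g)=1$. Since $\mu_{S,C}([\phi])$ is conjugation by $r(g)\inv$, it is trivial.
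\end{proof}

In particular, if $S\in\cB_k$ then these homomorphisms kill $N_{k-1}$, and they kill $H_{S'}$ for every other $S'\in\cB_k$. We next find their image and kernel on $H_S$.

\begin{lemma}\label{lem:image}
\leavevmode
\begin{enumerate}
\item If $O=\Out^0(A)$ then $\rho_S(H_S)=\FR_J$. If $O=U^0(A)$ then $\rho_S(H_S)$ contains $\FR$ with finite index.
\item The maps $\mu_{S,C}$ together send $H_S\cap\ker\rho_S$ onto $\prod_{C\text{ remote}}\Inn(B_S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the definition of $H_S$ we have $\rho_S(H_S)\le\FR_J$. Each generator of $\FR$ listed in Section~\ref{sec:free} lifts to $H_S$. Conjugation of $B_{S,C}$ by $x\in\lk(S)\setminus C$ lifts to $\chi_{x,C}$. If $\lk(u)=S$ and $x\in\lk(S)\setminus\{u\}$, then $u\le x$ and $u$ is not adjacent to $x$, so $u\mapsto u\inv$ and $u\mapsto ux$ lift by the same formulas.

Let $W$ be a flat component with $|W|\ge2$. It is an equivalence class, and $H_S$ acts on the factor $A_W$ through the $W\times W$ block on homology. If $O=\Out^0(A)$, the inversions and transvections within $W$ lie in $H_S$ and generate $\GL(A_W)$. If $O=U^0(A)$, this block is diagonal for every generator of $O$, so it takes finitely many values. This proves (1).

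For (2), the image lies in the product because $\mu_{S,C}$ lifts $\rho_S$. If $C$ is remote and $x\in\lk(S)$, then $\chi_{x,C}\in H_S\cap\ker\rho_S$. Its image under $\mu_{S,C}$ is conjugation by $x\inv$, and its image under each other $\mu_{S,C'}$ is trivial.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $S\in\cB_k$ and let $L_S\le H_S$ be the common kernel of $\rho_S$ and the $\mu_{S,C}$. Then $L_SN_{k-1}/N_{k-1}$ is polycyclic.
\end{lemma}

\begin{proof}
Write $Z=Z(A_S)$. An automorphism fixing $A_S$ pointwise preserves the centralizer $Z\times B_S$. Let $\widetilde L$ be the group of automorphisms that represent elements of $L_S$, fix every vertex of $S$ and of each non-full $S$-component, and induce the identity on $(Z\times B_S)/Z$.

We first show that $\widetilde L$ maps onto $L_SN_{k-1}/N_{k-1}$. Represent an element of $L_S$ by an automorphism $\phi$ fixing $A_S$ pointwise. Since $\rho_S([\phi])=1$, after composing with conjugation by an element of $B_S$ we may assume that $\phi$ induces the identity on $(Z\times B_S)/Z$. If the component $C$ is not flat, then $\phi$ acts on $A_{S\cup C}$ as conjugation by some $g_C$, and necessarily $g_C\in Z\times B_S$.

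Suppose $C$ is not full. Each standard generator $x$ of $Z\times B_S$ lies outside $C$ and has $\partial C\subseteq\st(x)$. So $C\setminus\st(x)$ is a union of components of $\G\setminus\st(x)$, and conjugating $C$ by $x$ is a product of partial conjugations. Hence the map $\psi_C$ that conjugates $C$ by $g_C$ and fixes all other vertices is an automorphism with class in $O$. Now $\partial C$ is a seam, since $C$ is a full $\partial C$-component and any vertex of $\lk(S)$ lies in $\lk(\partial C)\setminus C$. We have $\partial C\subsetneq S$, so
\[
[\psi_C]\in H_S\cap H_{\partial C}\le H_S\cap N_{k-1}\le L_S .
\]
Replacing $\phi$ by $\psi_C\inv\phi$ for each such $C$ gives an element of $\widetilde L$ with the same image modulo $N_{k-1}$.

It remains to show that $\widetilde L$ is polycyclic. Sending $\phi$ to the map $b\mapsto b\inv\phi(b)$ is a homomorphism from $\widetilde L$ to the finitely generated abelian group $\Hom(B_S,Z)$. An element $\phi$ of its kernel fixes $A_S\times B_S$ pointwise, and so fixes the flat components. It is therefore determined by the elements $g_C=z_Cb_C\in Z\times B_S$ for the full components $C$ that are not flat. If $C$ is remote then $\mu_{S,C}([\phi])$ is conjugation by $b_C\inv$, so $b_C\in Z(B_S)$. Otherwise $b_C$ centralizes the non-trivial free factor $B_{S,C}$, so $b_C\in Z(B_{S,C})$. In either case $g_C$ lies in a finitely generated abelian group $Z_C\le Z\times B_S$ that depends only on $C$. The kernel fixes each $Z_C$ pointwise, so composition in the kernel corresponds to multiplication of the tuples $(g_C)$. Hence the kernel is a quotient of a subgroup of $\prod_CZ_C$.
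\end{proof}

\subsection{The quotients}
Let $N_k'\le N_k$ be the common kernel of the $\rho_S$ with $S\in\cB_k$. Let $N_k''\le N'_k$ be the common kernel of the $\mu_{S,C}$ with $S\in\cB_k$. Then
\[
N_{k-1}\le N_k''\le N_k'\le N_k .
\]
These groups are normal in $G$, because the homomorphisms are defined on all of $O$ and their kernels are permuted by graph automorphisms.

\begin{theorem}\label{thm:layers}
For each $k\ge0$:
\begin{enumerate}
\item $N_k/N_k'$ is the direct product of the images $\overline H_S$ of the groups $H_S$ with $S\in\cB_k$. The map $\rho_S$ is injective on $\overline H_S$ and trivial on the other direct factors, and $g\overline H_Sg\inv=\overline H_{gS}$ for all $g\in G$.
\item $N_k'/N_k''$ is a RAAG.
\item $N_k''/N_{k-1}$ is polycyclic.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:normal}, each $\phi\in N_k$ is congruent modulo $N_{k-1}$ to a product $\prod_{S\in\cB_k}\phi_S$ with $\phi_S\in H_S$. By Lemma~\ref{lem:vanish}, $\rho_S(\phi)=\rho_S(\phi_S)$ and $\mu_{S,C}(\phi)=\mu_{S,C}(\phi_S)$. So the $\rho_S$ identify $N_k/N_k'$ with $\prod_S\rho_S(H_S)$. The statement about conjugation follows from Proposition~\ref{prop:normal} and the equation $\gamma H_S\gamma\inv=H_{\gamma S}$. This proves (1).

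In the same way, Lemma~\ref{lem:image}(2) identifies $N_k'/N_k''$ with $\prod_S\prod_{C\text{ remote}}\Inn(B_S)$, which is a RAAG.

Finally, $\phi\in N_k''$ if and only if $\phi_S\in L_S$ for every $S$. So $N_k''/N_{k-1}$ is the product of the finitely many polycyclic groups $L_SN_{k-1}/N_{k-1}$. These are normal, since $L_SN_{k-1}=H_SN_{k-1}\cap N_k''$. Hence their product is polycyclic.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The three groups are virtually torsion-free, so it suffices to show that they are tight.

Let $G$ be $\Out(A)$ or $U(A)$. We show by downward induction on $k$ that $G/N_k$ is tight. For large $k$ this is the finite group $G/O$, by Lemma~\ref{lem:generators}. Suppose that $G/N_k$ is tight.

Let $E\le G/N_k'$ be the preimage of a finite subgroup of $G/N_k$. Then $E$ acts on $\cB_k$ and contains $\prod_S\overline H_S$ with finite index. The homomorphism $\rho_S$ descends to the stabilizer $E_S$. By Theorem~\ref{thm:layers}(1) it induces a surjection
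\[
E_S\Big/\prod_{S'\ne S}\overline H_{S'}\longrightarrow\rho_S(E_S)
\]
which is injective on a subgroup of finite index, and so has finite kernel. The target contains $\rho_S(H_S)$ with finite index, permutes the conjugacy classes of the factors of $B_S$, and preserves $J$. By Lemma~\ref{lem:image}(1) and Proposition~\ref{prop:FR} it is tight; for $G=U(A)$ the proposition is applied with the empty set in place of $J$. Lemma~\ref{lem:product} now shows that $E$ is tight. Hence $G/N_k'$ is tight by Lemma~\ref{lem:extension}.

Next, $N_k'/N_k''$ is a RAAG, so all of its finite extensions are tight by Theorem~\ref{thm:ext}. Hence $G/N_k''$ is tight by Lemma~\ref{lem:extension}. The finite extensions of $N_k''/N_{k-1}$ are virtually polycyclic, so the same lemma shows that $G/N_{k-1}$ is tight. This completes the induction, and $G=G/N_{-1}$ is tight.

Finally, $\Aut(A)$ has the RAAG $\Inn(A)$ as a normal subgroup with tight quotient $\Out(A)$. It is tight by Theorem~\ref{thm:ext} and Lemma~\ref{lem:extension}.
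\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
There are finitely many orbits of simplices in $X$, each with finite stabilizer. So there are finitely many $G$-orbits of pairs $(F,\sigma)$, where $F$ is a subgroup fixing the simplex $\sigma$. Every finite subgroup occurs in such a pair, which gives the first statement. It also follows that the normalizer of a finite subgroup $F$ acts cocompactly on the contractible complex $X^F$. So does the centralizer, which has finite index in the normalizer. A torsion-free subgroup of finite index in either group acts freely, and therefore has a finite classifying space.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} Y. Antol\'in and A. Minasyan, \emph{Tits alternatives for graph products}, J. Reine Angew. Math. 704 (2015).

\bibitem{Ash} A. Ash, \emph{Small-dimensional classifying spaces for arithmetic subgroups of general linear groups}, Duke Math. J. 51 (1984).

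\bibitem{Bieri} R. Bieri, \emph{Homological dimension of discrete groups}, 2nd ed., Queen Mary College Mathematics Notes, 1981.

\bibitem{BCV} C. Bregman, R. Charney and K. Vogtmann, \emph{Outer space for RAAGs}, Duke Math. J. 172 (2023); arXiv:2007.09725.

\bibitem{BCV2} C. Bregman, R. Charney and K. Vogtmann, \emph{Finite groups of untwisted outer automorphisms of RAAGs}, arXiv:2308.09222.

\bibitem{CSV} R. Charney, N. Stambaugh and K. Vogtmann, \emph{Outer space for untwisted automorphisms of right-angled Artin groups}, Geom. Topol. 21 (2017).

\bibitem{ChVo} R. Charney and K. Vogtmann, \emph{Finiteness properties of automorphism groups of right-angled Artin groups}, Bull. Lond. Math. Soc. 41 (2009).

\bibitem{Che} V. Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000).

\bibitem{Cor} G. Corrigan, \emph{Realising VCD for untwisted automorphism groups of RAAGs}, arXiv:2501.03900.

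\bibitem{CuVo} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986).

\bibitem{DSW} M. Day, A. Sale and R. Wade, \emph{Calculating the virtual cohomological dimension of the automorphism group of a RAAG}, Bull. Lond. Math. Soc. 53 (2021).

\bibitem{DW} M. Day and R. Wade, \emph{Relative automorphism groups of right-angled Artin groups}, J. Topol. 12 (2019).

\bibitem{Fio} E. Fioravanti, \emph{Coarse-median preserving automorphisms}, Geom. Topol. 28 (2024).

\bibitem{FR} D. I. Fouxe-Rabinovitch, \emph{\"Uber die Automorphismengruppen der freien Produkte I, II}, Mat. Sbornik 8 (1940) and 9 (1941).

\bibitem{Gui} V. Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{GL1} V. Guirardel and G. Levitt, \emph{The outer space of a free product}, Proc. Lond. Math. Soc. 94 (2007).

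\bibitem{GL2} V. Guirardel and G. Levitt, \emph{Deformation spaces of trees}, Groups Geom. Dyn. 1 (2007).

\bibitem{GL3} V. Guirardel and G. Levitt, \emph{Trees of cylinders and canonical splittings}, Geom. Topol. 15 (2011).

\bibitem{HK1} S. Hensel and D. Kielak, \emph{Nielsen realization by gluing: limit groups and free products}, Michigan Math. J. 67 (2018).

\bibitem{HK2} S. Hensel and D. Kielak, \emph{Nielsen realisation for untwisted automorphisms of right-angled Artin groups}, Proc. Lond. Math. Soc. 117 (2018).

\bibitem{Lau} M. Laurence, \emph{A generating set for the automorphism group of a graph group}, J. London Math. Soc. 52 (1995).

\bibitem{LN} I. Leary and B. Nucinkis, \emph{Some groups of type VF}, Invent. Math. 151 (2003).

\bibitem{LP} I. Leary and N. Petrosyan, \emph{On dimensions of groups with cocompact classifying spaces for proper actions}, Adv. Math. 311 (2017).

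\bibitem{Luck} W. L\"uck, \emph{The type of the classifying space for a family of subgroups}, J. Pure Appl. Algebra 149 (2000).

\bibitem{LW} W. L\"uck and M. Weiermann, \emph{On the classifying space of the family of virtually cyclic subgroups}, Pure Appl. Math. Q. 8 (2012).

\bibitem{MV} B. Millard and K. Vogtmann, \emph{Cube complexes and abelian subgroups of automorphism groups of RAAGs}, arXiv:1902.00871.

\bibitem{PS} A. Parra and P. Scheffler, \emph{Characterizations and algorithmic applications of chordal graph embeddings}, Discrete Appl. Math. 79 (1997).

\bibitem{Rol} M. Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.

\bibitem{Sag} M. Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997).

\bibitem{Ser} H. Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989).

\end{thebibliography}

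\end{document}
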